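\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{R}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
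\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\title{Intermediate curvature and group cohomology in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brendle, Hirsch and Johne proved that $M^2\times\Torus^{n-2}$ has no metric of positive $(n-2)$-intermediate curvature if $n\leq7$. We show that, for every $n\geq3$, this curvature condition on a closed $n$-manifold kills the cohomology of the fundamental group in all degrees $\geq n-2$ and with all rational local coefficients, unless the universal cover contains expanders at every scale. For groups without expanders this proves the case $m=n-2$ of a conjecture of Mazurowski, Wang and Yao, with no restriction on the dimension. The proof uses a slicing by $\mu$-bubbles whose constants do not depend on the number of slices.
\end{abstract}

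\maketitle

\section{Introduction}

A closed manifold of positive Ricci curvature has finite fundamental group, so no rational cohomology class of degree one comes from this group. Positive scalar curvature has a similar effect in the top degree. This is Geroch's conjecture for the torus, and the $K(\pi,1)$ conjecture for general aspherical manifolds. The latter was proved for $n\in\{4,5\}$ by O.~Chodosh and C.~Li \cite{CL}, and for $n=5$ also by M.~Gromov \cite{Gromov5}. Recent preprints of OpenAI \cite{OA1,OA2} prove it in all dimensions, together with a bound for the Urysohn $(n-2)$-width. The product $\Sphere^2\times\Torus^{n-2}$ shows that scalar curvature cannot detect degree $n-2$.

S.~Brendle, S.~Hirsch and F.~Johne \cite{BHJ} found curvature conditions for the degrees in between.

\begin{definition}[Intermediate curvature \cite{BHJ}] \ \\
Let $1\leq m\leq n-1$. For an orthonormal basis $e_1,\dots,e_n$ of a tangent space of $(M^n,g)$ put
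\[
\mathcal C_m=\sum_{i=1}^m\sum_{j=i+1}^n\Rm(e_i,e_j,e_i,e_j).
\]
Inequalities such as $\mathcal C_m>0$ are understood to hold at all points and for all such bases.
\end{definition}

They showed that $M^{n-m}\times\Torus^m$ has no metric with $\mathcal C_m>0$ if $n\leq7$. Their curvature estimate needs $(m-2)(n-m-2)\leq2$, and K.~Xu \cite{Xu} gave counterexamples where this fails. In large dimensions only $m=1$, $2$, $n-2$ and $n-1$ remain. This paper is about $m=n-2$, where $2\,\mathcal C_{n-2}=\scal-2\sec(e_{n-1},e_n)$. The condition says that every sectional curvature is less than half the scalar curvature.

It is natural to ask whether $\Torus^{n-2}$ can be replaced by an arbitrary aspherical manifold, or by an arbitrary class in group cohomology. L.~Mazurowski, T.~Wang and X.~Yao \cite{MWY} conjectured that a closed manifold of dimension $n\leq7$ has no metric with $\mathcal C_m>0$ if its universal cover has no homology in degrees above $n-m$. For $m=n-2$ they proved this when $n\leq6$. We answer the question in all dimensions, for all groups without expanders (Corollaries \ref{cor:vanishing} and \ref{cor:MWY}).

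Our first theorem is local. The \emph{weighted curvature} of a Riemannian manifold $(Y,g)$ with a smooth function $\varphi$ is
\[
Q_\varphi=\scal-2\Delta\varphi-|\nabla\varphi|^2-2\kappa,\qquad \kappa(x)=\max\big\{0,\ \max_{\Pi\subset T_xY}\sec(\Pi)\big\}.
\]
We write $\|\cdot\|_1$ for the trace norm, that is, the sum of the singular values.

\begin{definition}[Admissible pair] \ \\
Let $(Y,g,\varphi)$ be oriented and without boundary. It need not be complete. Smooth maps $t:Y\to\R$ and $F:Y\to\R^k$ form an admissible pair if $\{t\geq0\}$ is compact and on this set
\begin{equation}\label{eq:admissible}
t^2Q_\varphi+\E(t,F)>0,\qquad\text{where}\quad\E(t,F)=|F|^2-2t\,\|dF\|_1-2\,|F|\,|dt|.
\end{equation}
\end{definition}

By \eqref{eq:admissible}, $F$ has no zero on $\{t=0\}$. Hence the fibers $F^{-1}(p)\cap\{t>0\}$ over small regular values $p$ are closed oriented submanifolds, and they all represent the same homology class of $\{t>0\}$. We call it the \emph{zero class}.

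\begin{theorem}[Zero classes of admissible pairs] \label{thm:slicing} \ \\
Let $k\geq0$, and let $(t,F)$ be an admissible pair on a manifold of dimension $k+3$, with $F$ taking values in $\R^k$. Then the zero class is represented by a closed oriented $3$-manifold, each of whose components has finite fundamental group.
\end{theorem}

No constant in \eqref{eq:admissible} depends on $k$. This is essential, because we apply the theorem to auxiliary manifolds of uncontrolled dimension.

Our second theorem concerns arbitrary groups. The \emph{radius} of a finitely supported probability measure $\mu$ on a metric space is $\rad\mu=\inf_x\int d(x,y)\,d\mu(y)$.

\begin{theorem}[Expanders at every scale] \label{thm:main} \ \\
Let $(M^n,g)$, $n\geq3$, be closed, connected and oriented, with $\mathcal C_{n-2}\geq1$. Let $\Mt\to M$ be a connected regular covering with group $\Gamma$. Assume that the map $H^{n-2}(\Gamma;V)\to H^{n-2}(M;V)$ is non-zero for some $\Q\Gamma$-module $V$. Then for every $D>0$ there is a finitely supported probability measure $\mu$ on $\Mt$ such that
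\begin{equation}\label{eq:concentrated}
|\rad\mu-D|\leq8\sqrt n\qquad\text{and}\qquad\Var_\mu f\leq64\,n\quad\text{for all $1$-Lipschitz $f:\Mt\to\R$.}
\end{equation}
\end{theorem}

Uniform measures on expander graphs are the standard examples of measures of large radius on which all Lipschitz functions have bounded variance.

\begin{definition}[Groups without expanders] \label{def:expanders} \ \\
A finitely generated group $\Gamma$, with a word metric, contains expanders if it carries finitely supported probability measures $\mu_j$ with $\max_\gamma\mu_j(\{\gamma\})\to0$, such that $\Var_{\mu_j}f$ is bounded uniformly in $j$ and in the $1$-Lipschitz function $f:\Gamma\to\R$.
\end{definition}

Having no expanders passes to finitely generated subgroups. It holds for every group that embeds coarsely in some $L^p$, $1\leq p<\infty$; see Remark \ref{rem:examples}. This covers, for example, all amenable, hyperbolic and linear groups.

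\begin{corollary}[Vanishing in codimension two] \label{cor:vanishing} \ \\
Let $M^n$, $n\geq3$, be a closed connected manifold with $\mathcal C_{n-2}>0$. Let $\pi_1(M)\to\Gamma$ be a homomorphism to a finitely generated group without expanders. Then
\[
H^j(\Gamma;V)\longrightarrow H^j(M;V)
\]
is zero for all $j\geq n-2$ and all $\Q\Gamma$-modules $V$.
\end{corollary}

The range of degrees is optimal, since the product of any closed $(n-3)$-manifold with a small round $\Sphere^3$ has $\mathcal C_{n-2}>0$.

\begin{corollary}[Nonexistence of metrics] \label{cor:MWY} \ \\
Let $n\geq3$. The following closed manifolds have no metric with $\mathcal C_{n-2}>0$.

(i) $M^2\times X^{n-2}$, where $X$ is aspherical and $\pi_1(X)$ has no expanders.

(ii) Any $M^n$ such that $\pi_1(M)$ has no expanders and the universal cover has no rational homology in degrees $\geq3$.

\noindent
The same holds for closed oriented manifolds with a map of non-zero degree to an oriented manifold as in (i) or (ii).
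\end{corollary}

Without any hypothesis on the group we obtain the following bound.

\begin{corollary}[Volume entropy] \label{cor:entropy} \ \\
Under the assumptions of Theorem \ref{thm:main}, the exponential volume growth rate of $\Mt$ is at least $1/(9\sqrt n)$.
\end{corollary}

We do not know whether Corollary \ref{cor:vanishing} holds for all groups. By Theorem \ref{thm:main}, a counterexample would have to contain expanders of every size, with no gaps. We also do not prove a bound for the Urysohn $(n-3)$-width.

\begin{remark}[Relation to earlier methods] \ \\
(i) Weighted slicings go back to R.~Schoen and S.-T.~Yau \cite{SY} and are used in \cite{BHJ}; $\mu$-bubbles are due to Gromov \cite{Gromov}. Trace norms occur in the descent argument of J.~Wang, Z.~Wang and B.~Zhu \cite{WWZ}. Inequality \eqref{eq:admissible} resembles the positivity condition for a Callias operator, compare \cite{CZ}.

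(ii) Our treatment of singular sets adapts ideas from the shielding theorem of M.~Lesourd, R.~Unger and Yau \cite{LUY}, and from the blow-up arguments of Y.~Bi, T.~Hao, S.~He, Y.~Shi and J.~Zhu \cite{BHHSZ}, of Brendle and Y.~Wang \cite{BW}, and of Bi and J.~Zhu \cite{BZ}. Those arguments change the metric conformally, which does not preserve our curvature condition. We change only the weight.

(iii) Detecting group cohomology by families of Lipschitz maps is the method of A.~Connes, Gromov and H.~Moscovici \cite{CGM}; see also A.~Dranishnikov \cite{Dr} and G.~Yu \cite{Yu}. The duality between Lipschitz maps to Hilbert space and Poincar\'e inequalities appears in work of R.~Tessera \cite{Te}.
\end{remark}

Section \ref{sec:variation} contains the curvature computations. Theorem \ref{thm:slicing} is proved in Section \ref{sec:slicing}. In Section \ref{sec:existence} we construct admissible pairs and prove Theorem \ref{thm:main}. The corollaries are derived in Section \ref{sec:applications}.

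\section{Weighted curvature and the second variation}\label{sec:variation}

We write $\Delta_\varphi=\Delta+\langle\nabla\varphi,\nabla\,\cdot\,\rangle$ and $S_\varphi=\scal-2\Delta\varphi-|\nabla\varphi|^2$. Thus $Q_\varphi=S_\varphi-2\kappa$, and
\begin{equation}\label{eq:weightchange}
S_{\varphi+\psi}=S_\varphi-2\Delta_\varphi\psi-|\nabla\psi|^2.
\end{equation}

\begin{lemma}[Constant weight] \label{lem:Q0} \ \\
If $n\geq3$ and $\mathcal C_{n-2}\geq1$, then $Q_0\geq2$.
\end{lemma}

\begin{proof}
We have $\scal-2\sec(\Pi)\geq2$ for all planes $\Pi$. Averaging over coordinate planes gives $\big(1-\frac2{n(n-1)}\big)\scal\geq2$, so $\scal\geq2$ as well.
\end{proof}

\begin{lemma}[Dimension three] \label{lem:three} \ \\
A closed connected $3$-manifold with $Q_\varphi>0$ has finite fundamental group.
\end{lemma}

\begin{proof}
For a unit vector $e$ we have $\scal-2\sec(e^\perp)=2\Ric(e,e)$. Hence $f=e^\varphi$ satisfies
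\[
\Ric(e,e)-f^{-1}\Delta f+\tfrac12|\nabla\log f|^2\geq\tfrac12Q_\varphi.
\]
By a theorem of Y.~Shen and R.~Ye \cite{ShenYe} (see also \cite[Section 2]{MWY}), a complete $3$-manifold on which the left-hand side has a positive lower bound is compact. We apply this to the universal cover.
\end{proof}

Let $h$ be a smooth function on $Y$. For sets $\Omega$ of locally finite perimeter we consider
\[
\mathcal A(\Omega)=\int_{\partial^*\Omega}e^\varphi-\int_\Omega h\,e^\varphi.
\]
Suppose that $\Omega$ minimizes $\mathcal A$ under compactly supported changes. By standard regularity theory \cite{Maggi}, $\Sigma=\partial\Omega$ is the union of a smooth hypersurface $\Sigma_\reg$ and a closed set $\Sing$ of Hausdorff dimension at most $\dim\Sigma-7$. The set $\Sing$ is empty if $\dim\Sigma<7$. Let $\nu$ be the outer normal of $\Sigma_\reg$, $A$ its second fundamental form and $H$ its mean curvature. The first and second variation formulas give $H+\partial_\nu\varphi=h$ and
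\begin{equation}\label{eq:stability}
\int_{\Sigma_\reg}\big(|\nabla\psi|^2-\mathcal J\psi^2\big)e^\varphi\geq0,\qquad\mathcal J=|A|^2+\Ric(\nu,\nu)-\nabla^2\varphi(\nu,\nu)+\partial_\nu h,
\end{equation}
for all $\psi\in C_c^\infty(\Sigma_\reg)$.

\begin{proposition}[Descent of the weighted curvature] \label{prop:descent} \ \\
Let $G$ be a positive smooth function on an open set $Y'\subset\Sigma_\reg$. Then there is a weight $\varphi'$ on $Y'$ whose weighted curvature $Q'$, for the induced metric, satisfies
\[
Q'\geq Q_\varphi+h^2+2\,\partial_\nu h-\frac{\Delta_\varphi G}{G}+\frac12|\nabla\log G|^2.
\]
The derivatives of $G$ are taken on $Y'$.
\end{proposition}

\begin{proof}
By \eqref{eq:stability} there is a smooth $v>0$ on $Y'$ with $\Delta_\varphi v+\mathcal Jv\leq0$. On compact components we take a first eigenfunction, and on the others we use \cite[Theorem 1]{FCS}. The identities
\[
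\scal_\Sigma=\scal-2\Ric(\nu,\nu)+H^2-|A|^2,\qquad\Delta_\Sigma\varphi=\Delta\varphi-\nabla^2\varphi(\nu,\nu)-H\,\partial_\nu\varphi
\]
show that
\[
S^\Sigma_\varphi=S_\varphi+h^2+2\,\partial_\nu h+|A|^2-2\mathcal J.
\]
Put $\varphi'=\varphi+\log v+\frac12\log G$, $a=\nabla\log v$ and $b=\nabla\log G$. By \eqref{eq:weightchange},
\[
S^\Sigma_{\varphi'}-S^\Sigma_\varphi\geq2\mathcal J-\frac{\Delta_\varphi G}G+2|a|^2+|b|^2-\big|a+\tfrac12b\big|^2=2\mathcal J-\frac{\Delta_\varphi G}G+\big|a-\tfrac12b\big|^2+\tfrac12|b|^2.
\]
Finally, the Gauss equation gives $\sec_\Sigma(\Pi)=\sec(\Pi)+\det(A|_\Pi)$. Therefore $2\kappa_\Sigma\leq2\kappa+|A|^2$.
\end{proof}

\section{Slicing admissible pairs}\label{sec:slicing}

In this section $(t,F)$ is an admissible pair on $(Y^{k+3},g,\varphi)$ with $k\geq1$. We will construct an admissible pair with the same zero class on a hypersurface.

Write $F=(F_1,\hat F)$ and $Y_+=\{t>0\}$. By compactness we may subtract small positive constants from $t$ and $F_1$ without affecting admissibility or the zero class. So we assume that $0$ is a regular value of both functions. Fix $c>0$ such that $t^2Q_\varphi+\E(t,F)\geq c$ on $\{t\geq0\}$. We use the prescribing function
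\[
h=F_1/t\qquad\text{on }Y_+.
\]

\begin{lemma}[Existence of the slice] \label{lem:bubble} \ \\
There is a set $\Omega\subset Y_+$ which minimizes $\mathcal A$ under compactly supported changes and has the following property. For every $\delta>0$ there is $\eps>0$ such that $\Omega$ agrees with $\{F_1>0\}$ on $\{0<t<\eps,\ |F_1|>\delta\}$.
\end{lemma}

\begin{proof}
Let $\Omega_j$ minimize $\mathcal A$, computed on $\{t>1/(2j)\}$, among the sets that agree with $\{F_1>0\}$ on $\{t\leq1/j\}$. A subsequence converges locally in $Y_+$ to a minimizer $\Omega$. It suffices to prove the stated property for $\Omega_j$, with $\eps$ independent of $j$.

Choose a smooth $\psi:Y\to[0,1]$ with $\psi=0$ on $\{F_1\geq\delta\}$ and $\psi=1$ on $\{F_1\leq\delta/2\}$. For small $\theta>0$ the function $s=t+\theta\psi$ has no critical point in $\{0\leq t\leq\theta\}$. There the field $X=\nabla s/|\nabla s|$ satisfies $|e^{-\varphi}\dv(e^\varphi X)|\leq C$. Take $\eps<\theta$ with $\delta/(2\eps)>C$, and put $O=\{t>0,\ s<\eps\}$. On $O$ we have $F_1>\delta/2$ and $h>C$. So $\Omega_j\cup O$ is a competitor, and the divergence theorem gives
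\[
0\leq\mathcal A(\Omega_j\cup O)-\mathcal A(\Omega_j)\leq\int_{O\setminus\Omega_j}\big(\dv(e^\varphi X)-he^\varphi\big).
\]
The integrand is negative. Hence $\Omega_j$ contains $O\supset\{0<t<\eps,\ F_1>\delta\}$ up to a null set. The argument for $\{F_1<-\delta\}$ is symmetric.
\end{proof}

Let $\Sigma=\Sigma_\reg\cup\Sing$ be the boundary of $\Omega$ in $Y_+$. On $\Sigma_\reg$ we put
\[
\hat Q=Q_\varphi+h^2+2\,\partial_\nu h,
\]
and we write $\E_\Sigma$ for the expression $\E$ formed with derivatives along $\Sigma_\reg$. Note that $\hat Q$ is bounded on $\Sigma_\reg\cap\{t\geq\eps\}$ for each $\eps>0$.

\begin{lemma}[Main inequality] \label{lem:maininequality} \ \\
On $\Sigma_\reg$ we have $t^2\hat Q+\E_\Sigma(t,\hat F)\geq c$.
\end{lemma}

\begin{proof}
We have $t^2h^2=F_1^2$ and $t^2\partial_\nu h=t\,\partial_\nu F_1-F_1\,\partial_\nu t$. The trace norm of a block matrix is at least the sum of the trace norms of its diagonal blocks. Together with the Cauchy--Schwarz inequality this gives
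\[
|\partial_\nu F_1|+\|d^\Sigma\hat F\|_1\leq\|dF\|_1,\qquad|F_1|\,|\partial_\nu t|+|\hat F|\,|d^\Sigma t|\leq|F|\,|dt|.
\]
Therefore $t^2\hat Q+\E_\Sigma(t,\hat F)\geq t^2Q_\varphi+\E(t,F)$.
\end{proof}

We have no control of $\Sigma$ near $\{t=0\}$, so we cut this region off. On $\{t=0\}$ we have $|F|^2-2|F||dt|\geq c$. By continuity there are $\delta,\eps_0>0$ such that
\begin{equation}\label{eq:collar}
|\hat F|^2-2t\,\|dF\|_1-2\,|\hat F|\,|dt|\geq c/2\qquad\text{on }\{0\leq t\leq\eps_0,\ |F_1|\leq\delta\}.
\end{equation}
After decreasing $\eps_0$, Lemma \ref{lem:bubble} shows that $\Omega$ agrees with $\{F_1>0\}$ on $\{t\leq\eps_0,\ |F_1|>\delta\}$, and that $|F_1|\leq\delta$ on $\Sigma\cap\{t\leq\eps_0\}$.

\begin{lemma}[Moving the boundary] \label{lem:shift} \ \\
There is $\eps\in(0,\eps_0)$ such that $\tau=t-\eps$ satisfies
\[
\tau^2\hat Q+\E_\Sigma(\tau,\hat F-p)\geq c/4\qquad\text{on }\Sigma_\reg\cap\{\tau\geq0\}
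\]
for all sufficiently small $p\in\R^{k-1}$.
\end{lemma}

\begin{proof}
Consider $s^2\hat Q+\E_\Sigma(t,\hat F)$, which is affine in $s^2$. Where $t\leq\eps_0$, it is at least $c/2$ for $s=0$ by \eqref{eq:collar}, and at least $c$ for $s=t$ by Lemma \ref{lem:maininequality}. So it is at least $c/2$ for $s=\tau\in[0,t]$. Where $t\geq\eps_0$, the function $\hat Q$ is bounded, and the same bound holds if $\eps$ is small. Finally, $\E_\Sigma(\tau,\hat F)\geq\E_\Sigma(t,\hat F)$, and subtracting $p$ changes $\E_\Sigma$ by $O(|p|)$.
\end{proof}

Since $\dim\Sing\leq k-5$, the set $\hat F(\Sing)\subset\R^{k-1}$ has measure zero. Fix a small $p\notin\hat F(\Sing)$, with $|p|^2<c/2$, which is a regular value of $\hat F$ both on $Y_+$ and on $\Sigma_\reg$. (For $k=1$ we have $\Sing=\emptyset$ and $p=0\in\R^0$.) Put
\[
F'=\hat F-p,\qquad Y'=\Sigma_\reg\cap\{t>\eps/2\},\qquad\Sing_0=\Sing\cap\{t\geq\eps/2\}.
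\]
The set $\Sing_0$ is compact. By \eqref{eq:collar}, the zeros of $F'$ on $\Sigma$ form a compact subset $\Sigma'$ of $Y'\cap\{t>\eps_0\}$.

\begin{lemma}[Preservation of the zero class] \label{lem:class} \ \\
With a suitable orientation, $\Sigma'$ represents the zero class of $(t,F)$.
\end{lemma}

\begin{proof}
The set $T=\hat F^{-1}(p)\cap Y_+$ is an oriented $4$-manifold. It misses $\Sing$ and is transverse to $\Sigma_\reg$, so $\Omega\cap T$ is a smooth domain in $T$ with boundary $\Sigma'$. By \eqref{eq:collar} we have $|F_1|>\delta$ on $T\cap\{t\leq\eps_0\}$. Let $p_1$ be a small regular value of $F_1|_T$. Then $\Omega\cap T$ and $\{F_1>p_1\}\cap T$ agree outside a compact subset of $T$. Hence their boundaries $\Sigma'$ and $F^{-1}(p_1,p)\cap Y_+$ are homologous.
\end{proof}

It remains to cut off the singular set.

\begin{lemma}[A potential with poles on the singular set] \label{lem:potential} \ \\
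Suppose $\Sing_0\neq\emptyset$, and let $\eta>0$. There is a smooth function $G\geq1$ on $Y'$ with the following properties.
\begin{itemize}
\item[(a)] $\Delta_\varphi G\leq\eta\,G$.
\item[(b)] For large $\Lambda$, the set $\{G>\Lambda\}$ lies in any prescribed neighborhood of $\Sing_0$, and $-\Delta_\varphi G/G$ exceeds any prescribed constant on it.
\item[(c)] For each $\Lambda$, the distance from $x$ to $\{G\leq\Lambda\}$ in $(Y',Gg)$ tends to infinity as $x\to\Sing_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $e=\dim\Sigma\geq7$ and $\beta=e-3$. Embed a neighborhood of $\{t\geq0\}$ isometrically in a Euclidean space. Since $H=h-\partial_\nu\varphi$ is bounded on $Y'$, so is the Euclidean mean curvature vector $\vec H$. For $y\in\Sing_0$ and $r=|x-y|$ we have, on $Y'$,
\[
\Delta r^{-\beta}=-\beta r^{-\beta-2}\big(e+\langle\vec H,x-y\rangle-(\beta+2)|\nabla r|^2\big).
\]
As $e-\beta-2=1$ and $\nabla\varphi$ is bounded, it follows that
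\[
\Delta_\varphi r^{-\beta}\leq-\beta r^{-\beta-2}+Cr^{-\beta-1}\leq-r^{-\beta-2}+C',
\]
with constants independent of $y$.

The $(e-6)$-dimensional Hausdorff measure of $\Sing_0$ is zero. So there are Euclidean balls $B_{\rho_j}(y_j)$ with $y_j\in\Sing_0$ and $\sum_j\rho_j^{e-6}<\infty$, such that every tail of the sequence covers $\Sing_0$. For $\theta>0$ put
\[
m_j=\theta\rho_j^{e-6},\qquad m=\sum_jm_j,\qquad G(x)=1+\sum_jm_j|x-y_j|^{-\beta}.
\]
The series converges smoothly away from $\Sing_0$, and $G\leq1+m\dist(\cdot,\Sing_0)^{-\beta}$. By Jensen's inequality,
\[
\Delta_\varphi G\leq-m^{-2/\beta}(G-1)^{1+2/\beta}+C'm.
\]
This proves (b), and it proves (a) if $\theta$ is small.

On $B_{2\rho_j}(y_j)$ we have $G\geq c_1\rho_j^{-3}$, where $c_1=2^{-\beta}\theta$. For large $j$, every path from $\{G\leq\Lambda\}$ to $B_{\rho_j}(y_j)$ therefore crosses $B_{2\rho_j}(y_j)\setminus B_{\rho_j}(y_j)$. Its length in the metric $Gg$ is at least $c_1^{1/2}\rho_j^{-1/2}$. This proves (c).
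\end{proof}

\begin{proposition}[The induction step] \label{prop:step} \ \\
There are a weight $\varphi'$ and a function $t'$ on $Y'$ such that $(t',F')$ is admissible and $t'>0$ on $\Sigma'$.
\end{proposition}

\begin{proof}
If $\Sing_0=\emptyset$, take $t'=\tau$, and apply Lemma \ref{lem:shift} and Proposition \ref{prop:descent} with $G=1$.

Otherwise take $G$ from Lemma \ref{lem:potential}, with $\eta\sup\tau^2<c/8$, and let $\varphi'$ be given by Proposition \ref{prop:descent}. Then
\begin{equation}\label{eq:tau}
\tau^2Q'+\E_\Sigma(\tau,F')>0\qquad\text{on }Y'\cap\{\tau\geq0\}.
\end{equation}
There is $\delta_1>0$ with $|F'|\geq\delta_1$ near $\Sing_0$. Choose $K>4\delta_1^{-2}\sup_{\{t\geq0\}}\|dF\|_1^2$. By (b) we can fix $\Lambda$ such that
\[
|F'|\geq\delta_1,\qquad Q'\geq K+\tfrac12|\nabla\log G|^2\qquad\text{on }\{G>\Lambda\}.
\]
Let $\Lambda'$ be a large constant. Truncating and smoothing the distance in (c), we get a smooth function $\ell$ on $Y'$ with $|d\ell|\leq2G^{1/2}$, with $\ell\leq1$ on $\{G\leq\Lambda\}$, and with $\ell>\Lambda'$ near $\Sing_0$. Define
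\[
\zeta=\frac{\delta_1}{16}\,(\Lambda'-\ell)\,G^{-1/2}.
\]
We take $\Lambda'$ so large that $\zeta>\tau+1$ on $\{G\leq\Lambda\}$. Where $\zeta\geq0$ we have $|d\zeta|\leq\frac12\zeta|\nabla\log G|+\delta_1/8$. So on $\{G>\Lambda,\ \zeta\geq0\}$,
\[
2|F'|\,|d\zeta|\leq\tfrac12\zeta^2|\nabla\log G|^2+\tfrac12|F'|^2+\tfrac14|F'|^2.
\]
By the choice of $K$, it follows that on this set
\begin{equation}\label{eq:zeta}
\zeta^2Q'+\E_\Sigma(\zeta,F')\geq K\zeta^2-2\zeta\,\|d^\Sigma F'\|_1+\tfrac14\delta_1^2>0.
\end{equation}

The set $Y''=\{\tau\geq0,\ \zeta\geq0\}\subset Y'$ is compact, since $\zeta<0$ near $\Sing_0$. For small $\alpha>0$ let $\chi$ be a smooth even convex function with $\chi(s)=|s|$ for $|s|\geq\alpha$. We smooth the minimum of $\tau$ and $\zeta$ by putting
\[
t'=\frac{\tau+\zeta}2-\chi\Big(\frac{\tau-\zeta}2\Big).
\]
Then $\{t'\geq0\}\subset Y''$. Where $|\tau-\zeta|>2\alpha$, the function $t'$ equals $\min\{\tau,\zeta\}$, and \eqref{eq:admissible} follows from \eqref{eq:tau} or \eqref{eq:zeta}. The remaining points of $Y''$ lie in the compact set $Y''\cap\{\zeta\leq\tau+1\}$, on which both \eqref{eq:tau} and \eqref{eq:zeta} hold with a uniform margin. At these points $t'$ is within $3\alpha$ of both functions, and $|dt'|\leq\max\{|d\tau|,|d\zeta|\}$. So \eqref{eq:admissible} holds there too if $\alpha$ is small.

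Finally, $\Sigma'\subset\{G\leq\Lambda\}$, and hence $t'=\tau>0$ on $\Sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slicing}]
We use induction on $k$. If $k=0$, then \eqref{eq:admissible} reads $t^2Q_\varphi>0$. So $\{t\geq0\}=\{t>0\}$ is a closed $3$-manifold with $Q_\varphi>0$, the zero class is its fundamental class, and Lemma \ref{lem:three} applies. If $k\geq1$, Proposition \ref{prop:step} gives an admissible pair on $Y'$ with zero class $[\Sigma']$. The claim follows from the induction hypothesis and Lemma \ref{lem:class}.
\end{proof}

\section{Existence of admissible pairs}\label{sec:existence}

In this section we prove Theorem \ref{thm:main}. We assume that for some $D>0$ no measure satisfies \eqref{eq:concentrated}, and we construct an admissible pair that contradicts Theorem \ref{thm:slicing}. Put
\[
\delta=\diam M,\qquad r=4\sqrt n,\qquad L_1=2(D+\delta+2)+2,\qquad L=L_1+2r.
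\]
Fix $o\in\Mt$. Let $P$ be the Rips complex of the orbit $\Gamma o$: its simplices are the subsets of diameter at most $2L_1$. The group $\Gamma$ acts on $P$ properly and cocompactly. A partition of unity gives an equivariant map $\Mt\to P$ which sends $x$ into the simplex spanned by the orbit points at distance less than $\delta+1$ from $x$.

For a manifold $W$ with a principal $\Gamma$-bundle $\Wt\to W$, we form the flat bundles
\[
N=\Mt\times_\Gamma\Wt,\qquad P_W=P\times_\Gamma\Wt
\]
over $W$, and the induced proper map $\iota:N\to P_W$. Each fiber $N_w$ is isometric to $\Mt$. Its orbit points are the vertices of the corresponding fiber of $P_W$. The module $V$ defines a local system on $W$, and hence on every space over $W$.

We begin with two topological lemmas.

\begin{lemma}[A compactly supported class] \label{lem:xi} \ \\
There are an oriented manifold $W^q$, a bundle $\Wt\to W$ and a class $\xi\in H_c^{q+n-2}(P_W;V)$ such that $\iota^*\xi\neq0$ in $H_c^{q+n-2}(N;V)$.
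\end{lemma}

\begin{proof}
Let $X$ be $P$ or $\Mt$. Its rational chain complex $C_*(X)$ is a bounded complex of finitely generated projective $\Q\Gamma$-modules. Poincar\'e duality identifies the finitely supported cochains of $\Wt$ with its chains. This gives an isomorphism, natural in $X$,
\[
H_c^{q+j}(X\times_\Gamma\Wt;V)\cong H^j\Hom_\Gamma\big(C_*(X),\,C_*(\Wt)\otimes V\big).
\]
The augmentation $C_*(\Wt)\to\Q$ maps the right-hand side to $H^j\Hom_\Gamma(C_*(X),V)=H^j_\Gamma(X;V)$. With $E\Gamma$ in place of $\Wt$ this map is an isomorphism. Since $C_*(P)$ is finitely generated, every class in $H^j_\Gamma(P;V)$ therefore comes from some finite subcomplex of $B\Gamma$.

Take a class in $H^{n-2}(\Gamma;V)$ that is non-zero on $M$, and apply this to its image in $H_\Gamma^{n-2}(P;V)$. Let $W$ be an open regular neighborhood of the resulting finite complex in some $\R^q$. We obtain $\xi$ such that $\iota^*\xi$ maps to a non-zero element of $H_\Gamma^{n-2}(\Mt;V)=H^{n-2}(M;V)$.
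\end{proof}

The next lemma trades local coefficients for one extra dimension. It is the reason why Theorem \ref{thm:slicing} is stated for three-dimensional zero classes.

\begin{lemma}[Realization of twisted classes] \label{lem:realization} \ \\
Let $U'$ be an open subset of a manifold $U$, let $V$ be a local system of rational vector spaces on $U$, and let $a\in H_j(U,U';V)$. There are a compact oriented $(j+1)$-manifold $Z$, a smooth map $(Z,\partial Z)\to(U,U')$ and a class $\theta\in H^1(Z;V)$ such that $\theta\cap[Z]$ is mapped to $a$.
\end{lemma}

\begin{proof}
The fiberwise classifying space of the abelian groups $V$ is a fibration $\hat U\to U$ with fiber $K(V,1)$. It carries a tautological class $\theta\in H^1(\hat U;V)$. Let $\hat U'$ be the preimage of $U'$. The rational Serre spectral sequence of $(\hat U,\hat U')$ has $E^2_{j,i}=H_j(U,U';\Lambda^iV)$. Multiplication by $2$ on $V$ acts on row $i$ by $2^i$, so all differentials vanish. Hence $a\in E^2_{j,1}$ is the leading term of a class $\hat a\in H_{j+1}(\hat U,\hat U';\Q)$. As $\theta$ restricts to the identity of $V$ on the fibers, $\theta\cap\hat a$ projects to $a$. By Thom's theorem \cite{Thom}, a positive multiple of $\hat a$ is represented by a compact oriented manifold $(Z,\partial Z)$. We pull $\theta$ back to $Z$ and divide by this multiple.
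\end{proof}

We now map the fibers of $N$ to $\R^k$ by a large finite family of Lipschitz functions. Balls and distances in $N$ are always taken in the fibers. Fix $W$ and $\xi$ as in Lemma \ref{lem:xi}, and a compact set $K\subset P_W$ on which $\xi$ is supported. Choose subsets of $N$ as follows:
\begin{itemize}
\item $N_1$ is compact and contains the vertices of all simplices that meet $K$;
\item $N_2$ is open, precompact, and contains the closed $L_1$-neighborhood of $N_1$;
\item $N_3$ is compact and contains the closed $3L$-neighborhood of $N_2$.
\end{itemize}

\begin{lemma}[Kuratowski coordinates] \label{lem:J} \ \\
There is a smooth bounded map $J:N\to\R^k$ whose components are $1$-Lipschitz on the fibers, with the following property. If $x_0\in N_2$, and $f$ is a $1$-Lipschitz function on the fiber of $x_0$ supported in $\bar B_{3L}(x_0)$, then $|J_i-f|\leq1$ on this fiber for some $i$. In flat local trivializations, $J|_{N_w}$ depends continuously on $w$ in the supremum norm.
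\end{lemma}

\begin{proof}
Choose finitely many flat trivializations $x_a:N|_{W_a}\to\Mt$ and functions $\chi_a\in C_c^\infty(W_a)$ with values in $[0,1]$, such that $\max_a\chi_a=1$ under $N_3$. Let $K'\subset\Mt$ be a compact set that contains $x_a(N_3|_{\operatorname{supp}\chi_a})$ for all $a$. By the Arzel\`a--Ascoli theorem there are finitely many bounded smooth $1$-Lipschitz functions $f_b$ on $\Mt$ such that each $1$-Lipschitz function supported in $K'$ is within $1$ of one of them. (The cover $\Mt$ is non-compact, since finite groups have no rational cohomology in positive degrees.) Take the functions $\chi_a\cdot f_b\circ x_a$ as the components of $J$.
\end{proof}

Taking $f=(L-d(x_0,\cdot))_+$ we see that
\begin{equation}\label{eq:separation}
|J(x)-J(x_0)|_\infty\geq\min\{d(x,x_0),L\}-2\qquad\text{for $x_0\in N_2$ and $x$ in the same fiber.}
\end{equation}
Define an open set $U\subset\R^k\times W$ and a relatively closed subset $C\subset U$ by
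\begin{align*}
U&=\{(z,w):\ |z-J(x)|_\infty<D+1\text{ for some }x\in N_2\cap N_w\},\\
C&=\{(z,w)\in U:\ \dist_\infty(z,J(N_w))\leq D\}.
\end{align*}
Let $\hat J:N\to\R^k\times W$ be the map $\hat J(x)=(J(x),w)$ for $x\in N_w$. By \eqref{eq:separation}, the open set $N'=\hat J^{-1}(U)\supset N_2$ is precompact in $N$. So $\hat J:N'\to C$ is proper.

\begin{lemma}[Extension of the class] \label{lem:extension} \ \\
There is a class $\eta\in H_c^{q+n-2}(C;V)$ such that $\hat J^*\eta$, extended by zero from $N'$ to $N$, equals $\iota^*\xi$.
\end{lemma}

\begin{proof}
For $(z,w)\in U$ put
\[
X(z,w)=\{x\in N_w:\ |J(x)-z|_\infty<D+\delta+2\}.
\]
This set contains a ball of radius $\delta+1$ centered in $N_2$, and hence an orbit point. By \eqref{eq:separation}, it lies in $B_{L_1}(x)$ for each of its points $x\in N_2$. So its orbit points span a simplex of $P_W$. Define $\Phi:U\to P_W$ by giving each orbit point $y\in N_w$ a barycentric coordinate proportional to $(D+\delta+2-|J(y)-z|_\infty)_+$.

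We claim that $\Phi^{-1}(K)\cap C$ is compact. Let $(z_j,w_j)$ be a sequence in this set. Then $X(z_j,w_j)$ contains a point of $N_1$, and also a point $x_j$ with $|J(x_j)-z_j|_\infty<D+\frac12$. So $x_j$ lies in the $L_1$-neighborhood of $N_1$. After passing to a subsequence, $x_j$ converges in $N_2$, and $(z_j,w_j)$ converges to a point of $U$. This point lies in the relatively closed set $\Phi^{-1}(K)\cap C$, which proves the claim. Thus $\eta=\Phi^*\xi|_C$ has compact support.

For $x\in N'$, both $\Phi(\hat J(x))$ and $\iota(x)$ lie in the simplex spanned by the orbit points of $X(\hat J(x))$. If the segment between them meets $K$, then $X(\hat J(x))$ meets $N_1$. In that case $x$ lies in the closed $L_1$-neighborhood of $N_1$, which is a compact subset of $N'$. This neighborhood also contains $\iota^{-1}(K)$. So the linear homotopy gives $\hat J^*\eta=\iota^*\xi$.
\end{proof}

By Alexander duality in the oriented manifold $U$, the class $\eta$ corresponds to a class
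\[
a\in H_{k-n+2}(U,U\setminus C;V).
\]
Lemma \ref{lem:realization} gives a compact oriented manifold $Z$ of dimension $k-n+3$, a class $\theta\in H^1(Z;V)$, and a map $(z,w):(Z,\partial Z)\to(U,U\setminus C)$. We may assume that this map is transverse to $\hat J$. Let
\[
Y=\{(u,x):\ u\in Z\setminus\partial Z,\ x\in N_{w(u)}\}.
\]
This is a flat bundle over the interior of $Z$ with fiber $\Mt$. It is oriented and has dimension $k+3$. We regard $J$, $z$ and $\theta$ as defined on $Y$.

\begin{lemma}[The zero set is essential] \label{lem:essential} \ \\
The set $\Sigma_0=\{J=z\}\subset Y$ is a closed oriented $3$-manifold, and $\theta\cap[\Sigma_0]\neq0$ in $H_2(Y;V)$.
\end{lemma}

\begin{proof}
The set $\Sigma_0$ is the transverse fiber product of $Z\to U$ and $\hat J:N'\to U$. It is closed, because $\hat J$ is proper and takes values in $C$, while $\partial Z$ is mapped to $U\setminus C$. Transverse pull-back of cycles is dual to pull-back in cohomology, and $\theta\cap[Z]$ represents the dual of $\eta$. So the image of $\theta\cap[\Sigma_0]$ in $H_2(N;V)$ is, up to sign, Poincar\'e dual to $\hat J^*\eta=\iota^*\xi$. This class is non-zero.
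\end{proof}

The map $J-z$ is too large to be admissible, since each of its $k$ components may have a gradient of length one. We multiply the components by weights whose squares add up to one. This is where we use that no measure satisfies \eqref{eq:concentrated}.

\begin{lemma}[Choice of weights] \label{lem:minimax} \ \\
There are smooth positive functions $\omega_1,\dots,\omega_k$ on $Z$ with $\sum_i\omega_i=1$ such that
\begin{equation}\label{eq:weights}
\sum_i\omega_i(u)\,\big(J_i(x)-z_i(u)\big)^2>r^2\qquad\text{for }x\in N_{w(u)},
\end{equation}
whenever $u\in\partial Z$ or $x\notin N_3$.
\end{lemma}

\begin{proof}
Fix $u\in Z$, and write $z=z(u)$ and $w=w(u)$. Choose $x_0\in N_2\cap N_w$ with $|z-J(x_0)|_\infty<D+1$. Choose $i_0$ such that $J_{i_0}$ is within $1$ of $(L-d(x_0,\cdot))_+$. Then
\begin{equation}\label{eq:far}
z_{i_0}-J_{i_0}(x)\geq L-D-3\geq2r\qquad\text{if }d(x,x_0)\geq L.
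\end{equation}

Suppose that $u\in\partial Z$. We claim that some probability vector $\omega'$ satisfies $\sum_i\omega_i'(J_i-z_i)^2>2r^2$ on $\bar B_L(x_0)$. If not, the minimax theorem gives a finitely supported probability measure $\mu$ on $\bar B_L(x_0)$ with
\[
\int(J_i-z_i)^2\,d\mu\leq2r^2\qquad\text{for all }i.
\]
Let $f$ be $1$-Lipschitz. After adding a constant we have $0\leq f\leq2L$ on $\bar B_L(x_0)$. Its restriction to this ball then extends to a $1$-Lipschitz function supported in $\bar B_{3L}(x_0)$. So $|f-J_i|\leq1$ on $\bar B_L(x_0)$ for some $i$, and
\[
(\Var_\mu f)^{1/2}\leq\sqrt2\,r+1,\qquad\int f\,d\mu-f(x_0)\leq\sqrt2\,r+(D+1)+2.
\]
For $f=d(x_0,\cdot)$ the second inequality gives $\rad\mu\leq D+\sqrt2\,r+3$. On the other hand, $(z,w)\notin C$. So for every $x\in N_w$,
\[
D<|z-J(x)|_\infty\leq\Big|z-\int J\,d\mu\Big|_\infty+\int d(x,\cdot)\,d\mu\leq\sqrt2\,r+\int d(x,\cdot)\,d\mu.
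\]
Hence $\rad\mu\geq D-\sqrt2\,r$. Since $\sqrt2\,r+3\leq8\sqrt n$, the measure $\mu$ satisfies \eqref{eq:concentrated}. This contradicts our assumption and proves the claim.

Put $\omega=\frac12(e_{i_0}+\omega')$ if $u\in\partial Z$, and $\omega=e_{i_0}$ otherwise. By \eqref{eq:far} and the claim, \eqref{eq:weights} holds with a positive margin outside $B_L(x_0)$, and on the whole fiber if $u\in\partial Z$. As $J$ is bounded, we may perturb $\omega$ to a positive vector. By the last assertion of Lemma \ref{lem:J}, the same vector works near $u$, with $x_0$ moved inside $N_2$ by the flat trivialization. For an interior point $u$ we use a neighborhood disjoint from $\partial Z$. Inequality \eqref{eq:weights} is convex in $\omega$, so a partition of unity completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On $Y$ we define
\[
F_i=r^{-1}\sqrt{\omega_i}\,(J_i-z_i),\qquad t=1-|F|^2.
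\]
By Lemma \ref{lem:minimax}, the set $\{t\geq0\}$ is compact. The map $F$ differs from $J-z$ by a positive diagonal matrix, so its zero set is $\Sigma_0$ and is cut out transversally.

Fix a metric $g_Z$ on $Z$. Give $Y$ the weight $\varphi=0$ and the metric that is locally the product $\lambda^2g_Z+g$. Let $\lambda\to\infty$. On $\{t\geq0\}$, the curvature of the first factor and the derivatives of $F$ along it tend to zero uniformly. Lemma \ref{lem:Q0} gives $Q_0\geq2-o(1)$. The derivative of $F$ along $\Mt$ has rank at most $n$, and its Hilbert--Schmidt norm is at most $r^{-1}(\sum_i\omega_i)^{1/2}=r^{-1}$. Hence
\[
\|dF\|_1\leq\frac{\sqrt n}r+o(1)=\frac14+o(1),\qquad|dt|\leq\frac{2|F|}r+o(1).
\]
Using $|F|^2=1-t$ and $4/r=n^{-1/2}<\frac35$, we obtain
\[
t^2Q_0+\E(t,F)\geq2t^2-\frac t2+\frac25(1-t)-o(1)\geq\frac14-o(1).
\]
So $(t,F)$ is admissible for large $\lambda$.

By Theorem \ref{thm:slicing}, $\Sigma_0$ is homologous in $Y$ to a closed $3$-manifold $\Sigma$ whose components have finite fundamental group. Since $V$ is rational, $H^1(\Sigma;V)=0$. Therefore $\theta\cap[\Sigma_0]=\theta\cap[\Sigma]=0$, which contradicts Lemma \ref{lem:essential}.
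\end{proof}

\section{Applications}\label{sec:applications}

Under the assumptions of Theorem \ref{thm:main}, let $\mu_j$ be the measure obtained for $D=j$. If $\mu_j(\bar B_\rho(x))\geq\eps$, then the variance bound for $d(x,\cdot)$ gives $\rad\mu_j\leq\rho+8\sqrt{n/\eps}$. Hence
\begin{equation}\label{eq:spread}
\sup_x\mu_j(\bar B_\rho(x))\to0\qquad\text{for every }\rho.
\end{equation}

\begin{lemma}[Truncation] \label{lem:truncation} \ \\
Let $d\geq1$, and let $\Mt\to M$ be a regular covering with group $\Gamma$. Assume that $H^d(\Gamma;V)\to H^d(M;V)$ is zero for all $\Q\Gamma$-modules $V$. Let $R_*\to\Q$ be a free resolution over $\Q\Gamma$. Then there is an augmentation-preserving $\Q\Gamma$-chain map $f':C_*(\Mt;\Q)\to R_*$ that vanishes in degrees $\geq d$. In particular, $H^j(\Gamma;V)\to H^j(M;V)$ is zero for all $j\geq d$.
\end{lemma}

\begin{proof}
Let $f$ be any augmentation-preserving chain map, and put $V=\partial R_d\subset R_{d-1}$. The cocycle $\partial:R_d\to V$ pulls back to $f_{d-1}\partial$. By assumption this equals $b\,\partial$ for some $b:C_{d-1}(\Mt;\Q)\to V$. Put $f'_j=f_j$ for $j<d-1$, $f'_{d-1}=f_{d-1}-b$, and $f_j'=0$ for $j\geq d$. This is an augmentation-preserving chain map, and any two such maps are chain homotopic.
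\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vanishing}]
Pull-back to a finite cover is injective on cohomology with rational local coefficients. So we may assume that $M$ is oriented. We may also replace $\Gamma$ by the image of $\pi_1(M)$, and rescale so that $\mathcal C_{n-2}\geq1$. By Lemma \ref{lem:truncation} it suffices to treat degree $n-2$.

If the map is non-zero in this degree, Theorem \ref{thm:main} gives the measures $\mu_j$. Push them forward by a quasi-isometry $\Mt\to\Gamma$. The pull-back of a $1$-Lipschitz function on $\Gamma$ is within a uniformly bounded distance of a function on $\Mt$ with uniformly bounded Lipschitz constant. So the variances stay bounded. By \eqref{eq:spread}, the atoms tend to zero. Thus $\Gamma$ contains expanders, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MWY}]
Maps of non-zero degree are injective on cohomology with rational local coefficients. By Corollary \ref{cor:vanishing}, it therefore suffices to show that $H^{n-2}(\Gamma;V)\to H^{n-2}(M;V)$ is non-zero for some $V$, where $M$ is the manifold in (i) or (ii) and $\Gamma$ is the group named there. In (i) we take the fundamental cohomology class of $X$, with coefficients in the rational orientation module.

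In (ii) we may pass to a double cover and assume that $M$ is oriented. Suppose that all these maps are zero. Let $C_*=C_*(\Mt;\Q)$, and let $f':C_*\to R'_*=R_{\leq n-3}$ be given by Lemma \ref{lem:truncation}. The composition of the diagonal, $1\otimes f'$ and the augmentation,
\[
C_*\to C_*\otimes C_*\to C_*\otimes R'_*\to C_*,
\]
is equivariantly chain homotopic to the identity. Each $R'_j$ is free, so $C_*\otimes_\Gamma R_j'$ is a direct sum of copies of $C_*$. It has homology only in degrees at most $2$. Since $j\leq n-3$, it follows that $H_n(C_*\otimes_\Gamma R'_*)=0$. Hence $H_n(M;\Q)=0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
We use random shifts of distance functions, as in \cite{MPX}. Let $\beta$ be larger than the growth rate. Then $\Theta(x)=\sum_\gamma e^{-\beta d(x,\gamma o)}$ converges, with tails that are small uniformly in $x$. Take independent random variables $g_\gamma^\pm$ with distribution function $\exp(-e^{-s})$, and put
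\[
u_\pm(x)=\sup_\gamma\big(\beta^{-1}g_\gamma^\pm-d(x,\gamma o)\big),\qquad f=\tfrac12(u_+-u_-).
\]
The variables $\beta u_\pm(x)-\log\Theta(x)$ are independent and have the same law as $g_\gamma^\pm$, whose variance is $\pi^2/6$. So $f$ is almost surely finite and $1$-Lipschitz, and $f(x)$ has mean zero and variance $\pi^2/(12\beta^2)$.

Define $f_\rho(x)$ in the same way, using only the orbit points in $B_\rho(x)$. For $\rho>\diam M$ it has the same law as $f(x)$. It equals $f(x)$ with probability tending to one as $\rho\to\infty$, uniformly in $x$. Moreover, $f_\rho(x)$ and $f_\rho(y)$ are independent if $d(x,y)>2\rho$. Therefore $\mathbb E[f(x)f(y)]\to0$ as $d(x,y)\to\infty$. By \eqref{eq:spread},
\[
64\,n\geq\mathbb E\big[\Var_{\mu_j}f\big]=\frac{\pi^2}{12\beta^2}-\iint\mathbb E[f(x)f(y)]\,d\mu_j\,d\mu_j\longrightarrow\frac{\pi^2}{12\beta^2}.
\]
Hence $\beta\geq\pi/\sqrt{768\,n}>1/(9\sqrt n)$.
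\end{proof}

\begin{remark}[Examples of groups without expanders] \label{rem:examples} \ \\
Let $\mu_j$ be as in Definition \ref{def:expanders}, with variances at most $R^2$. Suppose $\alpha\leq\mu_j(A)\leq\frac12$. The variance bound for $\dist(\cdot,A)$ shows that the $(3R/\sqrt\alpha)$-neighborhood of $A$ has measure at least $\frac34$. After we translate their supports far apart, the $\mu_j$ thus form a sparse subspace consisting of ghostly measured asymptotic expanders, in the sense of K.~Li, J.~\v Spakula and J.~Zhang \cite{LSZ}. These authors prove that a space of bounded geometry has no such subspace if it embeds coarsely in some $L^p$, $1\leq p<\infty$. They obtain the same conclusion for two groups of Arzhantseva and Tessera that do not embed coarsely in Hilbert space. Corollaries \ref{cor:vanishing} and \ref{cor:MWY} apply to all of these groups.
\end{remark}

\begin{thebibliography}{99}

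\bibitem{BHHSZ}
Y.~Bi, T.~Hao, S.~He, Y.~Shi and J.~Zhu, \textit{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769

\bibitem{BZ}
Y.~Bi and J.~Zhu, \textit{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528

\bibitem{BHJ}
S.~Brendle, S.~Hirsch and F.~Johne, \textit{A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024), 441--456

\bibitem{BW}
S.~Brendle and Y.~Wang, \textit{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473

\bibitem{CZ}
S.~Cecchini and R.~Zeidler, \textit{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024)

\bibitem{CL}
O.~Chodosh and C.~Li, \textit{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024), 707--740

\bibitem{CGM}
A.~Connes, M.~Gromov and H.~Moscovici, \textit{Group cohomology with Lipschitz control and higher signatures}, Geom. Funct. Anal. 3 (1993), 1--78

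\bibitem{Dr}
A.~Dranishnikov, \textit{Lipschitz cohomology, Novikov conjecture, and expanders}, arXiv:math/0205172

\bibitem{FCS}
D.~Fischer-Colbrie and R.~Schoen, \textit{The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211

\bibitem{Gromov}
M.~Gromov, \textit{Four lectures on scalar curvature}, arXiv:1908.10612

\bibitem{Gromov5}
M.~Gromov, \textit{No metrics with positive scalar curvatures on aspherical 5-manifolds}, arXiv:2009.05332

\bibitem{LUY}
M.~Lesourd, R.~Unger and S.-T.~Yau, \textit{The positive mass theorem with arbitrary ends}, J. Differential Geom. 128 (2024)

\bibitem{LSZ}
K.~Li, J.~\v Spakula and J.~Zhang, \textit{Measured asymptotic expanders and rigidity for Roe algebras}, arXiv:2010.10749

\bibitem{Maggi}
F.~Maggi, \textit{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012

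\bibitem{MWY}
L.~Mazurowski, T.~Wang and X.~Yao, \textit{On the topology of manifolds with positive intermediate curvature}, arXiv:2503.13815

\bibitem{MPX}
G.~Miller, R.~Peng and S.~C.~Xu, \textit{Parallel graph decompositions using random shifts}, Proceedings of SPAA, 2013

\bibitem{OA1}
OpenAI, \textit{Positive scalar curvature forces rational inessentiality}, preprint (2026), github.com/openai/math

\bibitem{OA2}
OpenAI, \textit{Positive scalar curvature and uniform codimension-two width}, preprint (2026), github.com/openai/math

\bibitem{SY}
R.~Schoen and S.-T.~Yau, \textit{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979), 159--183

\bibitem{ShenYe}
Y.~Shen and R.~Ye, \textit{On the geometry and topology of manifolds of positive bi-Ricci curvature}, arXiv:dg-ga/9708014

\bibitem{Te}
R.~Tessera, \textit{Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities}, J. Topol. Anal. 1 (2009), 87--100

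\bibitem{Thom}
R.~Thom, \textit{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. 28 (1954), 17--86

\bibitem{WWZ}
J.~Wang, Z.~Wang and B.~Zhu, \textit{Scalar-mean rigidity theorem for compact manifolds with boundary}, preprint (2024)

\bibitem{Xu}
K.~Xu, \textit{Dimension constraints in some problems involving intermediate curvature}, arXiv:2301.02730

\bibitem{Yu}
G.~Yu, \textit{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240

\end{thebibliography}

\end{document}
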